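\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Op}{Op}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\hh}{\mathbb H}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\ee}{\mathbf e}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Hecke Eigenvalues over Quadratic Polynomials in Short Weight Intervals]{Hecke Eigenvalues over Quadratic Polynomials in Weight Intervals of Length $K^{3/16}$ and Mass Equidistribution}
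\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth sums of Hecke eigenvalues over the values of a quadratic polynomial, of length up to the weight. We prove square-root cancellation in mean square over the holomorphic forms of weight $|k-K|\le K^\theta$ for every $3/16\le\theta<1$. For irreducible polynomials this was known for $\theta>1/3$, and the analogous result for split polynomials and Maass forms was known for $\theta\ge1/5$. The main new ingredient is a power saving for the norm of a lattice sum of oscillatory integral operators. We deduce the expected bounds, in intervals of length $K^{3/16}$, for the quantum variance on compact arithmetic surfaces and for the second moment of symmetric square $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\SL_2(\rr)$ be the group of norm one units in a maximal order of an indefinite quaternion algebra over $\mathbb Q$. For even $k$, let $H_k(\Gamma)$ be an orthonormal basis of holomorphic Hecke cusp forms of weight $k$. Each $f\in H_k(\Gamma)$ defines a probability measure
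\[
\mu_f=y^k|f(z)|^2\,\frac{dx\,dy}{y^2}
\]
on $\Gamma\backslash\hh$. According to the mass equidistribution conjecture \cite{RS,LS}, these measures tend to the normalized hyperbolic area $\tilde\nu$ as $k\to\infty$. For a smooth compactly supported $g$, the Lindel\"of hypothesis predicts that $\mu_f(g)-\tilde\nu(g)\ll k^{-1/2+\epsilon}$. The corresponding prediction for the quantum variance is
\begin{equation}\label{eq:variance}
\sum_{|k-K|\le K^\theta}\ \sum_{f\in H_k(\Gamma)}|\mu_f(g)-\tilde\nu(g)|^2\ll_{g,\epsilon}K^{\theta+\epsilon}.
\end{equation}
This statement gets stronger as $\theta$ decreases, and its strongest form is the following.

\begin{conj}[Quantum Variance in a Single Weight]\label{conj:single}
The bound \eqref{eq:variance} holds with $\theta=0$.
\end{conj}

For $\Gamma=\SL_2(\zz)$, Luo and Sarnak \cite{LS} expressed $\mu_f(g)$ through shifted convolution sums and proved \eqref{eq:variance} for $\theta>1/3$. By the Hecke relations, these are sums of Hecke eigenvalues over the split polynomials $x(x+m)$. Mass equidistribution for this group was later proved by Holowinsky and Soundararajan \cite{HS}. When $\Gamma$ is cocompact, Nelson \cite{Nelson} showed that the relevant sums run over irreducible quadratic polynomials. Creech \cite{Creech} proved square-root cancellation in those sums on average for $\theta>1/3$, and deduced \eqref{eq:variance} in the same range.

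The exponent $1/3$ also appears in the work of Jung \cite{Jung} on Maass forms, and in that of Lam \cite{Lam2} on the second moment of symmetric square $L$-functions, which corresponds to the polynomial $x^2$. For Maass forms, Khan and Young \cite{KY} lowered it to $1/5$ for the polynomial $x^2$. Very recently Wang, Wang and Zhu \cite{WWZ} reached $1/5$ for the polynomials $x(x+m)$, and hence for the quantum variance of Maass forms on the modular surface. Both papers start from the Kuznetsov formula, apply Poisson summation to the modulus of the Kloosterman sums, and finish with a large sieve inequality.

In this paper we obtain the exponent $3/16$ for holomorphic forms of any fixed level and for every quadratic polynomial, irreducible or not. We do not prove Conjecture \ref{conj:single}. For a single weight our bounds exceed the expected ones by a factor $k^{3/16}$.

We use the circle method and the large sieve to reduce to a bilinear form with arbitrary coefficients, roughly
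\begin{equation}\label{eq:model}
\sum_{h}\ \sum_{d_1\equiv d_2\ (\mathrm{mod}\ h)}v(d_2)\overline{v(d_1)}\,
e\Big(\frac{Kh}{\sqrt{d_1}+\sqrt{d_2}}\Big).
\end{equation}
Once the congruence is detected by additive characters, \eqref{eq:model} becomes a sum of oscillatory integral operators indexed by a two-dimensional lattice. Estimating each operator separately gives the exponent $1/5$. To find cancellation between the operators, we apply van der Corput differencing to them twice. The resulting fourfold products move points of phase space only slightly, so their sum can be estimated by its Hilbert--Schmidt norm on small squares. This leaves an ordinary exponential sum.

Several ingredients have classical sources. Our dissection of the circle is an exact variant of Jutila's method of overlapping arcs \cite{Jutila}. The coefficients $v(d)$ play the role of the half-integral weight Fourier coefficients in the work of Blomer \cite{Blomer} and Templier and Tsimerman \cite{TT} on a fixed form. Bilinear forms resembling \eqref{eq:model} arise in the study of analytic twists of Rankin--Selberg coefficients \cite{HSZ}. The decomposition of phase space follows the familiar proof of the Calder\'on--Vaillancourt theorem.

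We write $e(x)=e^{2\pi ix}$. The notation $F\lessapprox G$ means $F\ll_\epsilon K^\epsilon G$ for every $\epsilon>0$. A quantity is \emph{negligible} if it can be made $O(K^{-j})$ for any fixed $j$. A smooth function, which may depend on our parameters, is \emph{inert} if its support lies in a fixed compact set and each of its derivatives is $O(1)$. A \emph{superposition} is an integral against a complex measure of total variation $O(1)$. Weights $k$ are always even.

\subsection{Modular Forms, the Voronoi Formula, and the Large Sieve}

Fix $N\ge1$ and let $\Bc_k(N)$ be an orthonormal basis of $S_k(\Gamma_0(N))$. We normalize Fourier coefficients by
\[
f(z)=\Gamma(k-1)^{-1/2}\sum_{n\ge1}\rho_f(n)(4\pi n)^{(k-1)/2}e(nz),
\]
and put $\rho_f(0)=0$. If $f$ is a newform with Hecke eigenvalues $\lambda_f(n)$, then
\begin{equation}\label{eq:newform}
\rho_f(n)=\rho_f(1)\lambda_f(n),\qquad |\rho_f(1)|^2\asymp_N\frac1{kL(1,\sym^2f)},\qquad k^{-\epsilon}\ll L(1,\sym^2f)\ll k^\epsilon ,
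\end{equation}
where the lower bound for the $L$-value is that of \cite{HL}. We use two further facts about cusp forms.

\begin{lemma}[Voronoi Formula, see {\cite[Appendix A]{KMV}}]\label{lem:voronoi}
Let $f\in S_k(\Gamma_0(N))$, $N\mid u$, $a\bar a\equiv1\pmod u$ and $F\in C_c^\infty(0,\infty)$. Then
\[
\sum_{m\ge1}\rho_f(m)e\Big(\frac{am}u\Big)F(m)=\frac{2\pi i^k}{u}\sum_{m\ge1}\rho_f(m)e\Big(-\frac{\bar am}u\Big)\int_0^\infty F(x)J_{k-1}\Big(\frac{4\pi\sqrt{mx}}u\Big)dx.
\]
\end{lemma}

\begin{lemma}[Large Sieve in Short Intervals, \cite{Lam1}]\label{lem:sieve}
For $1\le M\le K^{1/2}$, $Y\ge1$ and any complex numbers $\alpha_m$,
\[
\sum_{K\le k\le K+M}\ \sum_{f\in\Bc_k(N)}\Big|\sum_{m\le Y}\alpha_m\rho_f(m)\Big|^2\ll_{N,\epsilon}(KY)^\epsilon\Big(M+\frac YK\Big)\sum_{m\le Y}|\alpha_m|^2 .
\]
\end{lemma}

We also use the additive large sieve \cite[Theorem 7.7]{IK}, van der Corput's second derivative test \cite[Chapter 8]{IK}, and stationary phase with parameters \cite[Section 7.7]{Hor}.

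\subsection{Statements of the Main Theorems}

Write $\norm\psi_{W^{T,\infty}}=\sum_{j\le T}\sup|\psi^{(j)}|$.

\begin{thm}\label{thm:main}
Fix $N\ge1$, $l>1$, $0\le\theta<1$ and $\epsilon>0$. There is an integer $T$, depending only on $\epsilon$, with the following property. Let $K\ge2$ and $1\le X\le K^2$, and let $\psi$ be smooth and supported in $(1/l,l)$. Let $q(x)=Ax^2+Bx+C$ be an integer valued quadratic polynomial of discriminant $D$, with $|A|,|D|\le K^2$ and $|B|\le|A|X/l$. Then
\[
\frac1X\sum_{|k-K|\le K^\theta}\ \sum_{f\in\Bc_k(N)}\Big|\sum_{r\ge1}\rho_f(|q(r)|)\psi\Big(\frac rX\Big)\Big|^2
\ll A^4(1+|D|)\Big(1+\frac{X^2}{K^2}\Big)K^{\max(\theta,3/16)+\epsilon}\norm\psi_{W^{T,\infty}}^2 .
\]
The implied constant depends only on $N,l,\theta,\epsilon$. The factor $1+|D|$ may be omitted if $|D|\le X^2K^{-19/16}$.
\end{thm}

\begin{remark}
By \eqref{eq:newform}, a newform enters with the harmonic weight $1/(kL(1,\sym^2f))$. The main theorem of \cite{Creech} gives the bound $(1+|D|^{3/2})K^{\theta+\epsilon}$ for $\theta>1/3$. It assumes that $q$ is irreducible, $X\ll K$, $A\ll X^{\epsilon/10}$, $B\ll X^{1/2}$ and $D\ll X$. In that range Theorem \ref{thm:main} gives $(1+|D|)K^{\theta+\epsilon}$ for all $\theta\ge3/16$. Here $K^\theta$ is the size of the diagonal term.
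\end{remark}

\begin{remark}
In level one, $\lambda_f(n)\lambda_f(n+m)=\sum_{c\mid(n,m)}\lambda_f(n(n+m)/c^2)$. So the theorem also gives the exponent $3/16$ for the shifted convolution sums of \cite{LS} with a fixed shift $m\neq0$. At the exponent $1/5$, the Maass form estimate of \cite{WWZ} has no loss in the shift for $m^2<X$. Our range without loss is smaller.
\end{remark}

Combining the theorem with Nelson's work gives the following.

\begin{cor}\label{cor:variance}
Let $\Gamma$ be cocompact and let $\Psi$ be a Hecke--Maass form on $\Gamma\backslash\hh$. For $3/16\le\theta<1$,
\[
\sum_{|k-K|\le K^\theta}\ \sum_{f\in H_k(\Gamma)}|\mu_f(\Psi)-\tilde\nu(\Psi)|^2\ll_{\Psi,\theta,\epsilon}K^{\theta+\epsilon}.
\]
\end{cor}

\begin{cor}[Effective Mass Equidistribution in Each Weight]\label{cor:single}
With $\Gamma$ and $\Psi$ as above and $\delta>0$, all but $O_{\Psi,\epsilon}(k^{3/16+2\delta+\epsilon})$ of the forms $f\in H_k(\Gamma)$ satisfy $|\mu_f(\Psi)-\tilde\nu(\Psi)|\le k^{-\delta}$. For $\delta<13/32$ this is almost every form of weight $k$.
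\end{cor}

The exponent $1/3$ gives the last statement only for $\delta<1/3$. Finally, we may take $q(x)=x^2$.

\begin{cor}\label{cor:sym}
We have
\[
\sum_{|k-K|\le K^{3/16}}\ \sum_{f\in H_k(\SL_2(\zz))}|L(1/2,\sym^2f)|^2\ll_\epsilon K^{19/16+\epsilon}.
\]
\end{cor}

This is the Lindel\"of bound on average, in shorter intervals than those of \cite{Lam2} and \cite{KY}.

\subsection{Outline of the Paper}

Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}. In Sections \ref{sec:reductions}--\ref{sec:dual} we reduce it to Proposition \ref{prop:meanvalue}, an inequality for arbitrary sequences. In Section \ref{sec:offdiag} we derive that inequality from an operator estimate, Proposition \ref{prop:operators}. The operator estimate is proved in Section \ref{sec:operators}, apart from two derivative computations which are left to Section \ref{sec:derivatives}. The corollaries are proved in Section \ref{sec:applications}. Results labelled as lemmas are quoted from the literature, and propositions are proved here.

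\section{Cancellation over Quadratic Polynomials}\label{sec:proof}

\subsection{Initial Reductions}\label{sec:reductions}

Put
\[
H=K^{1/32},\qquad M=H^6=K^{3/16}.
\]
By positivity and subdivision, it suffices to treat the weights $K\le k\le K+M$ with $K$ large. For a family of numbers $S=(S_f)$ we write
\[
\norm S^2=\sum_{K\le k\le K+M}\ \sum_{f\in\Bc_k(N)}|S_f|^2 .
\]
We take $\psi$ to be inert. For a given $\epsilon$ the argument uses only a bounded number of its derivatives, so the dependence on $\norm\psi_{W^{T,\infty}}$ follows by homogeneity.

We may assume that $A>0$. Set $\tilde r=r+B/(2A)$, so that $q(r)=A\tilde r^2-D/(4A)$. By the hypothesis on $B$, the weight $\psi(r/X)$ is a function of $\tilde r/X$ supported in $[1/(2l),2l]$. Since $2A,2B\in\zz$, splitting $r$ by parity produces polynomials with integer coefficients. It replaces $(A,D,X)$ by $(4A,4D,X/2)$ and leaves $\tilde r/X$ unchanged. After renaming, we therefore have $A,B,C\in\zz$ and must estimate
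\[
S_f=\sum_{r\in\zz}\rho_f(|q(r)|)\psi(\tilde r/X).
\]

Put $Z=AX^2$ and $U=(Z/KM)^{1/2}$. In this sum $|q(r)|\ll Z+|D|$, and each value occurs at most four times. Lemma \ref{lem:sieve} gives
\[
\norm S^2\lessapprox XM\big(1+U^2+|D|/K\big).
\]
This proves the theorem when $U^2\le1+|D|$. Under the hypothesis of its last assertion we have $|D|\ll U^2$, so it also proves that assertion when $U\le1$. It remains to show that
\begin{equation}\label{eq:goal}
\norm S^2\lessapprox A^3\Big(1+\frac Z{K^2}\Big)XM\qquad\text{if }U\ge1\text{ and }|D|\ll U^2 .
\end{equation}
We assume these two conditions from now on.

\subsection{Breaking Up the Circle}

We need an exact dissection in which every arc lies at distance about $U^{-2}$ from its fraction. Near rationals with small denominator, this forces us to use denominators of size $RU$ with $R>1$. These will carry small weights.

\begin{prop}\label{prop:circle}
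There are a constant $c=c(N)$ and smooth functions $\chi_{R,u,a}$, supported in $c^{-2}\le|t|\le c^2$, with the following properties. They are indexed by the powers of two $1\le R\le2U$, the multiples $u$ of $N$ in $[RU/c,cRU]$, and the reduced classes $a$ modulo $u$. For every continuous function $F$ of period $1$,
\begin{equation}\label{eq:circle}
\int_0^1F(\alpha)\,d\alpha=\frac1{U^2}\sum_R\sum_{u,a}\int_\rr\chi_{R,u,a}(t)F\Big(\frac au+\frac t{U^2}\Big)dt .
\end{equation}
Moreover, for each $R$ and each $j\ge0$,
\begin{equation}\label{eq:chi}
\sum_{u,a}\int_\rr|\chi_{R,u,a}^{(j)}(t)|^2dt\ll_{j,N}U^2R^{-4}.
\end{equation}
\end{prop}

\begin{proof}
For $\alpha\in\rr$, the vectors $\mathbf v=(u/U,\,U(u\alpha-a))$ with $(u,a)\in\zz^2$ form a lattice of covolume $1$. Let $\mathbf v_0,\mathbf v_1$ be a basis in which $\mathbf v_0$ is a shortest vector. Its length $\lambda=\lambda(\alpha)$ lies in $[1/U,2]$. Call $\mathbf v$ admissible if it is primitive and $N\mid u$. Choose a smooth $\phi(x,y)\ge0$ which equals $1$ when $x,|y|\in[2/c,c/2]$ and vanishes unless $x,|y|\in[1/c,c]$. Define
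\[
\Phi(\alpha)=\sum_RR^{-4}\sum_{\mathbf v\text{ admissible}}\phi(\mathbf v/R).
\]
A primitive vector other than $\pm\mathbf v_0$ has length at least $1/\lambda$. Hence only $R\gg1/\lambda$ contribute, and each such $R$ contributes $O(R^2)$ terms. It follows that $\Phi^{(j)}(\alpha)\ll U^{2j}\lambda^2$.

We claim that $\Phi(\alpha)\gg\lambda^2$ if $c$ is large. Take $R\in[1/\lambda,2/\lambda]$. Write the vector with $(u,a)=(0,1)$ as $j_0\mathbf v_0+i_0\mathbf v_1$, and choose $1\le i\le N$ with $i\equiv i_0\pmod N$. As $(i_0,j_0)=1$, there is a class of $j$ modulo $iN$ on which $j\equiv j_0\pmod N$ and $(i,j)=1$. The corresponding vectors $j\mathbf v_0+i\mathbf v_1$ are admissible. They are spaced at most $N^2\lambda$ apart on a line whose distance from the origin lies in $[R/2,NR]$.

Consider the segment of this line of length $20N^2R$ centered at the point nearest the origin. Each coordinate is an affine function on the segment, and its maximum modulus is between $R/4$ and $11N^2R$. It is therefore smaller than $2R/c$ in modulus only on an interval of relative length $O(1/c)$. For large $c$ there remains a subsegment of length $5N^2R$ on which $\phi(\pm\mathbf v/R)=1$ for one choice of sign. This subsegment contains $\gg R/\lambda\gg R^2$ admissible vectors, and the claim follows.

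Now define $\chi_{R,u,a}(t)=R^{-4}\phi(\mathbf v/R)/\Phi(\alpha)$ at $\alpha=a/u+t/U^2$. The support condition and \eqref{eq:circle} are immediate, and each derivative of $\chi_{R,u,a}$ is $O(R^{-4}\lambda(\alpha)^{-2})$. If $\lambda(\alpha)\le y<1$, then $u\alpha$ is within $y/U$ of an integer for some $1\le u\le yU$. The set of such $\alpha\in[0,1]$ has measure at most $2y^2$. So the left side of \eqref{eq:chi} is
\[
\ll U^2\int_{\lambda(\alpha)\gg1/R}R^2\cdot R^{-8}\lambda(\alpha)^{-4}\,d\alpha\ll U^2R^{-4}.\qedhere
\]
\end{proof}

\subsection{Reduction Using Voronoi and Poisson Summation}\label{sec:dual}

Fix $W\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/(4l),4l]$. Since $|D|\ll Z/KM$, we have
\[
S_f=\int_0^1\Big(\sum_m\rho_f(m)W\big(\sqrt{m/Z}\big)e(m\alpha)\Big)\Big(\sum_r\psi(\tilde r/X)e(-q(r)\alpha)\Big)d\alpha .
\]
Applying \eqref{eq:circle} gives $S_f=\sum_RS_{R,f}$. There are $O(\log K)$ values of $R$, so it suffices to prove \eqref{eq:goal} for each $S_R$.

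The variable $t$ carries the weight $\chi_{R,u,a}(t)e(tD/4AU^2)$. By Fourier inversion we write this as $\omega_0(t)\int\gamma_{u,a}(s)e(st)\,ds$, with $\omega_0$ a fixed cutoff to $|t|\asymp1$. Since $|D|\ll U^2$, the bound \eqref{eq:chi} gives $\sum_{u,a}|\gamma_{u,a}(s)|^2\ll_jU^2R^{-4}(1+|s|)^{-j}$. Our estimates will involve a bounded number of derivatives of $\omega_0(t)e(st)$. By Minkowski's inequality, we may thus replace the weight by $\gamma_{u,a}\omega_1(t)$, where $\omega_1$ is inert, supported on $|t|\asymp1$, and
\begin{equation}\label{eq:gamma}
\sum_{u,a}|\gamma_{u,a}|^2\ll U^2R^{-4}.
\end{equation}

Put $\Lambda=KM=Z/U^2$. Lemma \ref{lem:voronoi} in $m$ and Poisson summation in $r$ give
\begin{equation}\label{eq:dual}
S_{R,f}=4\pi\Lambda X\sum_{m\ge1}\rho_f(m)\sum_{n\in\zz}\sum_{u,a}\frac{\gamma_{u,a}}{u^2}\,e\Big(-\frac{\bar am}u\Big)G(a,n;u)\,I ,
\end{equation}
where
\begin{align*}
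G(a,n;u)&=\sum_{r\ (\mathrm{mod}\ u)}e\Big(-\frac{aq(r)+n\tilde r}u\Big),\\
I&=i^k\iiint\omega_1(t)\,wW(w)\psi(\xi)\,J_{k-1}\Big(\frac{4\pi w\sqrt{mZ}}u\Big)e\Big(\Lambda t(w^2-\xi^2)+\frac{nX\xi}u\Big)dw\,d\xi\,dt .
\end{align*}
We set
\[
Y=\frac{KR^2}M=R^2H^{26},\qquad d=m-\frac{n^2}{4A},\qquad \vartheta(m,n)=\arcsin\sqrt{d/m}\quad(d>0).
\]

\begin{prop}\label{prop:integral}
With a negligible total error in \eqref{eq:dual}, we may replace $I$ by
\[
\frac{e^{\mp iK\vartheta(m,n)}}{K^2M}\,V_\pm\Big(\frac m{M^2Y},\frac dY,\frac u{RU},\frac{k-K}M\Big).
\]
Here $\pm$ is the sign of $n$. The functions $V_\pm$ are inert, and on their support the first two variables are positive and $\asymp1$.
\end{prop}

\begin{proof}
Let $\mu=2\sqrt{mZ}/(u\Lambda)$, $\nu=nX/(u\Lambda)$ and $\beta=(k-1)/(2\pi\Lambda)\asymp1/M$. Then
\begin{equation}\label{eq:munu}
\mu^2=4\Big(\frac{RU}u\Big)^2\frac m{M^2Y},\qquad \mu^2-\nu^2=\frac4{M^2}\Big(\frac{RU}u\Big)^2\frac dY .
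\end{equation}
If $\mu+|\nu|\ge K$, then $I\ll_j(\mu+|\nu|)^{-j}$. This follows by integrating by parts in $\xi$, or in $w$ using $(x^jJ_j(x))'=x^jJ_{j-1}(x)$. Lemma \ref{lem:sieve} bounds $\rho_f(m)$ polynomially in $K$ and $m$, so these terms may be discarded. There remain $K^{O(1)}$ terms.

Insert Bessel's integral
\[
i^kJ_{k-1}(x)=\frac1{2\pi i}\int_{-\pi/2}^{3\pi/2}e^{-ix\cos\varphi-i(k-1)\varphi}\,d\varphi .
\]
The phase becomes $\Lambda(tw^2-\mu w\cos\varphi-t\xi^2+\nu\xi-\beta\varphi)$, which is quadratic in $w$ and $\xi$. Stationary phase in these two variables gives, up to a negligible error,
\[
I=\frac1\Lambda\iint V_0\Big(t,\frac{\mu\cos\varphi}{2t},\frac\nu{2t}\Big)\,e\Big(\Lambda\Big(\frac{\nu^2-\mu^2\cos^2\varphi}{4t}-\beta\varphi\Big)\Big)d\varphi\,dt .
\]
Here $V_0$ is inert. On its support $|t|\asymp1$, and the other two variables are positive and $\asymp1$. Thus $n$, $t$ and $\cos\varphi$ have the same sign. The substitution $(t,\varphi)\mapsto(-t,\pi-\varphi)$ conjugates the exponential up to a factor $-1$, so it is enough to treat $n>0$.

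Put $s=\mu\sin\varphi$. Then $\sqrt{\mu^2-s^2}\asymp1$, the $j$-th derivative in $s$ of the new amplitude is $O((1+|s|)^j)$, and the phase is
\[
\Lambda\Big(\frac{s^2-(\mu^2-\nu^2)}{4t}-\beta\arcsin\frac s\mu\Big).
\]
Its derivative in $s$ is $\Lambda\big(s/2t-\beta/\sqrt{\mu^2-s^2}\big)$. This has size $\Lambda(|s|+\beta)$ unless $s$ is positive and $\asymp\beta$. Since $\Lambda\beta^2\asymp K/M$, a dyadic partition and integration by parts restrict us smoothly to $s\asymp\beta$. In particular $\mu\asymp1$. Integration by parts in $t$ then restricts us to $\mu^2-\nu^2=\beta^2\sigma^2$ with $\sigma\asymp1$.

With $s=\beta s'$, the phase is $\Lambda\beta^2$ times
\[
\frac{s'^2-\sigma^2}{4t}-\frac1\beta\arcsin\frac{\beta s'}\mu .
\]
This function has bounded derivatives in all variables and parameters. Its only critical point is $s'=\sigma$, $t=\sigma\nu/2$, where its Hessian determinant is $-\sigma^2/4t^4$. Stationary phase shows that $I$ is $\Lambda^{-2}\beta^{-1}e^{-i(k-1)\vartheta(m,n)}$ times an inert function of $\mu$, $\sigma$ and $M\beta$, up to a negligible error. Finally, $\Lambda^2\beta\asymp K^2M$, and $M\vartheta(m,n)$ is a function of $m/M^2Y$ and $d/Y$ with bounded derivatives. By \eqref{eq:munu}, we can absorb everything except $e^{-iK\vartheta(m,n)}/K^2M$ into $V_+$.
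\end{proof}

The arithmetic factor in \eqref{eq:dual} depends only on $d$ and on $n$ modulo $2A$. Indeed, let $n=n_0+2Aj$. The substitution $r\mapsto r-\bar aj$ gives $G(a,n;u)=G(a,n_0;u)e(\bar a(Aj^2+n_0j)/u)$. Hence
\begin{equation}\label{eq:gauss}
e\Big(-\frac{\bar am}u\Big)G(a,n;u)=e\Big(-\frac{\bar a}u\Big(d+\frac{n_0^2}{4A}\Big)\Big)G(a,n_0;u),
\end{equation}
and $d+n_0^2/4A$ is an integer. Expanding the square also gives $|G(a,n_0;u)|^2\le(2A,u)u\le2Au$.

The rest of the section is devoted to the following inequality, which no longer involves modular forms.

\begin{prop}\label{prop:meanvalue}
Let $n_0\in\zz$, and let $v$ be any function on $\zz-n_0^2/4A$ supported on $d\asymp Y$. Then
\[
\sum_{m\asymp M^2Y}\Big|\sum_{\substack{n>0\\ n\equiv n_0\ (\mathrm{mod}\ 2A)}}v\Big(m-\frac{n^2}{4A}\Big)e^{iK\vartheta(m,n)}\Big|^2\lessapprox R^2M\sqrt{AY}\,\norm v_2^2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
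Insert Proposition \ref{prop:integral} into \eqref{eq:dual}. Keep the restrictions $m\asymp M^2Y$ and $d\asymp Y$, and separate the four variables of $V_\pm$ by Fourier inversion. Split $n$ by its sign and by its class $n_0$ modulo $2A$. By \eqref{eq:gauss}, the sum over $u$ and $a$ becomes a function $v(d)$ with
\[
|v(d)|=\Big|\sum_{u,a}\frac{\gamma'_{u,a}}{u^2}G(a,n_0;u)\,e\Big(-\frac{\bar a}u\Big(d+\frac{n_0^2}{4A}\Big)\Big)\Big|,\qquad|\gamma'_{u,a}|=|\gamma_{u,a}| ,
\]
for $d\asymp Y$. The additive large sieve and \eqref{eq:gamma} give
\[
\norm v_2^2\ll(Y+R^2U^2)\frac A{(RU)^3}\frac{U^2}{R^4}=\Big(1+\frac Z{K^2}\Big)\frac{AY}{R^7U}.
\]
Apply Lemma \ref{lem:sieve} to the sum over $m$, where $M+M^2Y/K\ll MR^2$. Then apply Proposition \ref{prop:meanvalue} to each of the $4A$ pieces, after conjugating or replacing $n$ by $-n$. We obtain
\[
\norm{S_R}^2\lessapprox\frac{A^2X^2}{K^2}\cdot MR^2\cdot R^2M\sqrt{AY}\cdot\Big(1+\frac Z{K^2}\Big)\frac{AY}{R^7U}=A^3\Big(1+\frac Z{K^2}\Big)XM .
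\]
This is \eqref{eq:goal}.
\end{proof}

\subsection{Diagonal and Off-Diagonal Contributions}\label{sec:offdiag}

We first state the operator estimate that we need. For $x,y>0$ and $p=(p_1,p_2)$ with $p_1>0$, let
\[
\phi(x,y,p)=\frac{p_2}{p_1}(x^2-y^2)+\frac1\tau\arctan\frac{\tau p_1}{x+y}.
\]
This is smooth in the small parameter $\tau$, including at $\tau=0$, where the second term is $p_1/(x+y)$. Let $a(x,y)$ be inert and supported where $x,y\asymp1$. Define an operator on $L^2(\rr)$ by
\[
\Tc_pF(x)=P^{1/2}\int a(x,y)\,e(P\phi(x,y,p))F(y)\,dy .
\]
At $\tau=0$ we have $\phi_{xy}=2p_1/(x+y)^3\neq0$. H\"ormander's theorem on oscillatory integral operators therefore applies.

\begin{lemma}[\cite{Hor73}]\label{lem:hormander}
For $P\ge1$, $p_1\asymp1$, $p_2\ll1$ and small $\tau$, we have $\norm{\Tc_p}\ll1$.
\end{lemma}

\begin{prop}\label{prop:operators}
Let $1\le L\le H$, $P\asymp L^2H^{24}$, $\tau\ll H^{-6}$ and $Q_1\asymp Q_2\gg L^2H^5$. Put $\Lc=Q_1^{-1}\zz\times Q_2^{-1}\zz$. Let $\omega$ be inert and supported where $p_1\asymp1$. Then, uniformly in the real linear form $\ell$,
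\[
\Big\lVert\sum_{p\in\Lc}\omega(p)e(\ell(p))\Tc_p\Big\rVert\lessapprox\frac{Q_1^2}L .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:meanvalue}]
Majorize the range of $m$ by an inert function of $m/M^2Y$ supported where $m\asymp M^2Y$, and open the square. We obtain variables $n_1,n_2\asymp M\sqrt{AY}$ and $d_j=m-n_j^2/4A$. Put $h=n_1-n_2$. This is a multiple of $2A$, and by symmetry we may take $h\ge0$. From
\begin{equation}\label{eq:d1d2}
d_2-d_1=\frac{h(n_1+n_2)}{4A}
\end{equation}
we see that $h\ll\sqrt{AY}/M=\sqrt A\,RH^7$.

\emph{The diagonal and small $h$.} Each $d$ arises from $O(M\sqrt Y)$ pairs $(m,n)$. By Cauchy--Schwarz, any one value of $h$ contributes $O(M\sqrt Y\norm v_2^2)$. This deals with the $O(R)$ values $h\ll\sqrt A\,R$. We divide the others smoothly into dyadic ranges
\[
h\asymp Q_1:=\kappa\sqrt{AY}/M,\qquad H^{-7}\le\kappa\ll1 .
\]

\emph{The bilinear form.} Take $h,d_1,d_2$ as the variables of summation. By \eqref{eq:d1d2} we have $n_2=2A(d_2-d_1)/h-h/2$. So the condition $n_2\equiv n_0\pmod{2A}$ says that
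\[
\xi=\frac{d_2-d_1}h-\frac{h+2n_0}{4A}
\]
is an integer. When it holds, $m=d_2+n_2^2/4A$ is an integer as well. In any case $h\xi\in\zz$. We can therefore detect the condition by $h^{-1}\sum_{g\in\zz}\Omega(g/h)e(g\xi)$, for any compactly supported $\Omega$ whose integer translates sum to $1$. There are two possible classes of $h$ modulo $4A$. On each of them, $e(-g(h+2n_0)/4A)$ is an additive character in $g$. We detect the class by averaging additive characters in $h$.

The weight on $m$, together with the condition $n_2>0$, is given on our ranges by an inert function of $(d_2-d_1)/\kappa Y$, $h/Q_1$ and $d_2/Y$. We separate these variables by Fourier inversion. For the phase, write $\vartheta_j=\vartheta(m,n_j)$ and observe that
\[
\tan\frac{\vartheta_2-\vartheta_1}2=\frac{\cos\vartheta_1-\cos\vartheta_2}{\sin\vartheta_1+\sin\vartheta_2}=\frac h{2\sqrt A(\sqrt{d_1}+\sqrt{d_2})}.
\]
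Thus the dyadic piece is a superposition of sums
\[
\mathcal O=\sum_{h,g}\frac{w(h/Q_1)}h\Omega\Big(\frac gh\Big)e(\alpha_1h+\alpha_2g)\sum_{d_1,d_2}v_2(d_2)\overline{v_1(d_1)}\,e\Big(\frac gh(d_2-d_1)+\frac K\pi\arctan\frac h{2\sqrt A(\sqrt{d_1}+\sqrt{d_2})}\Big).
\]
Here $w$ is the dyadic cutoff, $\alpha_1,\alpha_2\in\rr$, and $|v_1|=|v_2|=|v|$.

\emph{Rescaling.} Put
\[
\tau=\frac\kappa{2M},\qquad P=\frac{K\tau}\pi\asymp\kappa H^{26},\qquad b=\Big\lceil\frac YP\Big\rceil\asymp\frac YP,\qquad Q_2=\frac{bP}YQ_1\asymp Q_1 .
\]
Choose $\Omega(x)=\sum_{0\le j<b}\Omega_0(bx-j)$, where $\Omega_0\in C_c^\infty(\rr)$ is fixed and its integer translates sum to $1$. In the $j$-th term, replace $g$ by $g'=bg-jh$. Detect the condition $g'\equiv-jh\pmod b$ by averaging additive characters. In the variables
\[
p=(h/Q_1,\,g'/Q_2)\in\Lc,\qquad x=\sqrt{d_2/Y},\qquad y=\sqrt{d_1/Y},
\]
we then have
\begin{equation}\label{eq:O}
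\mathcal O\ll\frac1{Q_1}\sum_{0\le j<b}\sup_\ell\Big|\sum_{p\in\Lc}\omega(p)e(\ell(p))\sum_{d_1,d_2}v_2(d_2)\overline{v_1(d_1)}\,e\Big(\frac{j(d_2-d_1)}b\Big)a(x,y)e(P\phi(x,y,p))\Big| .
\end{equation}
Here $\omega$ is inert, and $a$ is a fixed cutoff equal to $1$ on the range of summation.

\emph{Passage to integrals.} As a function of $d_1,d_2$, the derivatives of order $i$ of $a\,e(P\phi)$ are $O(b^{-i})$. Its Fourier transform is thus negligible at frequencies beyond $\beta=K^\epsilon/b$. Let $\varphi$ be a real even Schwartz function whose Fourier transform is compactly supported and equals $1$ on $[-1,1]$. Up to a negligible error, $a\,e(P\phi)$ is unchanged by convolution with $\beta\varphi(\beta\,\cdot)$ in each variable. So the sums over $d_1,d_2$ in \eqref{eq:O} become integrals against the functions
\[
F_{i,j}(t)=\sum_dv_i(d)e(jd/b)\,\beta\varphi(\beta(t-d)),\qquad i=1,2 .
\]
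Intervals of length $O(\beta)$ about the points $j/b$ cover $\rr/\zz$ at most $O(K^\epsilon)$ times. By Plancherel's theorem, $\sum_j\norm{F_{i,j}}_2^2\ll K^\epsilon\norm v_2^2$. Substituting $t=Yx^2$ and $t=Yy^2$, and using Cauchy--Schwarz in $j$, we find that
\[
\mathcal O\lessapprox\frac Y{Q_1P^{1/2}}\norm v_2^2\,\sup_\ell\Big\lVert\sum_{p\in\Lc}\omega(p)e(\ell(p))\Tc_p\Big\rVert .
\]

The operator norm here is $\lessapprox Q_1^2/(\kappa^{1/2}H)$. For $\kappa\le H^{-2}$ this follows from Lemma \ref{lem:hormander}, since $Q_1\ge1$. For $\kappa>H^{-2}$ it follows from Proposition \ref{prop:operators} with $L=\min(1,\kappa^{1/2})H$, since $Q_1\ge\kappa H^7$. Therefore
\[
\mathcal O\lessapprox\frac{Q_1Y}{\kappa H^{14}}\norm v_2^2=\frac{\sqrt{AY}}M\,R^2H^{12}\norm v_2^2=R^2M\sqrt{AY}\norm v_2^2 .\qedhere
\]
\end{proof}

\subsection{Sums of Oscillatory Integral Operators}\label{sec:operators}

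We now prove Proposition \ref{prop:operators}. Put
\begin{equation}\label{eq:parameters}
Q=L^2H^5,\qquad\varrho=\frac{LH^3}{Q^2}=L^{-3}H^{-7},\qquad\text{so that}\qquad P\varrho^2\asymp Q^2L^{-8}\ge H^6 .
\end{equation}
Split $\Lc$ into the cosets of $\lceil Q_1/Q\rceil\Lc$, and rename this sublattice $\Lc$. Its two spacings are $\asymp1/Q$. With $p$ running over one coset, it suffices to show that
\begin{equation}\label{eq:Mgoal}
\mathcal M=Q^{-2}\sum_p\omega(p)e(\ell(p))\Tc_p\qquad\text{satisfies}\qquad\norm{\mathcal M}\lessapprox L^{-1}.
\end{equation}
By a finite partition of unity, we may assume that $a$ and $\omega$ are supported in small discs about points $(x_0,y_0)$ and $p_0$. The radii are chosen small enough for the arguments below. By compactness, they do not depend on $K$.

\subsubsection*{Differencing}
Let $\mathsf A_p$ be operators which vanish for $p$ outside a bounded set. Let $\mathcal S\subset\Lc$ be a finite set of vectors of length $O(1)$. The Hilbert space form of van der Corput's inequality is
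\begin{equation}\label{eq:vdc}
\Big\lVert Q^{-2}\sum_p\mathsf A_p\Big\rVert^2\ll\Big\lVert\frac1{|\mathcal S|^2}\sum_{s,s'\in\mathcal S}Q^{-2}\sum_p\mathsf A_p^*\mathsf A_{p+s-s'}\Big\rVert .
\end{equation}
To prove it, write $\sum_p\mathsf A_pF=\sum_p|\mathcal S|^{-1}\sum_s\mathsf A_{p+s}F$ and apply Cauchy--Schwarz to the $O(Q^2)$ values of $p$.

First let $\mathcal S$ consist of $\lceil LH\rceil$ consecutive lattice points on the $p_2$-axis. The linear form $\ell$ contributes only constants of modulus $1$. Using Lemma \ref{lem:hormander} for $s=s'$, we get
\begin{equation}\label{eq:first}
\norm{\mathcal M}^2\ll\frac1{LH}\Big(1+\sum_\delta\norm{\mathcal W_\delta}\Big),\qquad\mathcal W_\delta=Q^{-2}\sum_p\overline{\omega(p)}\omega(p+\delta)\Tc_p^*\Tc_{p+\delta}.
\end{equation}
Here $\delta=(0,\delta_2)\in\Lc$ and $0<|\delta|\ll LH/Q$. Next apply \eqref{eq:vdc} to $\mathcal W_\delta$, with $\mathcal S$ a box of $\lceil H^2\rceil\times\lceil H^2\rceil$ lattice points. This gives
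\begin{equation}\label{eq:second}
\norm{\mathcal W_\delta}^2\ll H^{-4}+\Big\lVert\sum_\Delta c_\Delta\mathcal X_\Delta\Big\rVert,\qquad\mathcal X_\Delta=Q^{-2}\sum_p\omega_{\delta,\Delta}(p)\,\Tc_{p+\delta}^*\Tc_p\Tc_{p+\Delta}^*\Tc_{p+\Delta+\delta}.
\end{equation}
Here $\Delta\in\Lc$, $0<|\Delta|\ll H^2/Q$, $0\le c_\Delta\le H^{-4}$, and $\omega_{\delta,\Delta}$ is inert. Note that $|\delta|,|\Delta|\ll H^{-3}$. We will prove that
\begin{equation}\label{eq:Xgoal}
\Big\lVert\sum_\Delta c_\Delta\mathcal X_\Delta\Big\rVert\lessapprox\frac1{L^4}\cdot\frac{LH}{Q|\delta|}.
\end{equation}
By \eqref{eq:second}, this gives $\norm{\mathcal W_\delta}\lessapprox L^{-2}(LH/Q|\delta|)^{1/2}$. Then \eqref{eq:first} gives \eqref{eq:Mgoal}.

\subsubsection*{The symbol of a fourfold product}
Let $\mathcal FF(\eta)=P^{1/2}\int F(y)e(-Py\eta)\,dy$, which is a unitary operator. For a function $\sigma$ of $z=(y,\eta)$, define
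\[
\Op(\sigma)F(y)=P^{1/2}\int\sigma(y,\eta)e(Py\eta)\mathcal FF(\eta)\,d\eta .
\]
The Hilbert--Schmidt norm of $\Op(\sigma)$ is $P^{1/2}\norm\sigma_2$. Let $z_0=(y_0,\eta_0)$, where $\eta_0=-\phi_y(x_0,y_0,p_0)$ at $\tau=0$. Near $(z_0,p_0)$ define
\begin{equation}\label{eq:Hdef}
\Hc(z,p)=\frac{p_1}s-\frac{2y}{\sqrt s},\qquad s=p_1\eta-2p_2y .
\end{equation}
We write $\partial_\ee$ for the derivative in $p$ along a vector $\ee$.

\begin{prop}\label{prop:symbol}
Up to an operator of negligible norm, $\mathcal X_\Delta=\Op(\sigma_\Delta)$ with
\[
\sigma_\Delta(z)=Q^{-2}\sum_pa_\Delta(z,p)\,e\big(P|\delta||\Delta|F_\Delta(z,p)\big).
\]
The function $a_\Delta$ is inert and supported near $(z_0,p_0)$. The function $F_\Delta$ is real, and $F_\Delta=\partial_\ee\Hc+O(H^{-3})$ with $\ee=\pm\Delta/|\Delta|$. The same error bound holds for every fixed derivative in $z$ and $p$.
\end{prop}

\begin{proof}
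Applying the fourfold product to $y\mapsto e(Py\eta)$, we see that its symbol is
\[
P^2\int\overline{a(x_1,y)}a(x_1,y_1)\overline{a(x_2,y_1)}a(x_2,y_2)\,e(P\Phi)\,dx_1\,dy_1\,dx_2\,dy_2,
\]
where
\[
\Phi=-\phi(x_1,y,p+\delta)+\phi(x_1,y_1,p)-\phi(x_2,y_1,p+\Delta)+\phi(x_2,y_2,p+\Delta+\delta)+(y_2-y)\eta .
\]
Outside a small neighborhood of $\eta_0$, integration by parts in $y_2$ shows that the symbol is $O_j((P(1+|\eta|))^{-j})$. This part has negligible Hilbert--Schmidt norm.

At $z=z_0$, $p=p_0$, $\delta=\Delta=0$ and $\tau=0$, the phase has the critical point $x_1=x_2=x_0$, $y_1=y_2=y_0$. The $(x_1,x_2)$ block of its Hessian vanishes there, and the determinant is $\phi_{xy}^4\neq0$. We apply stationary phase with the parameters $z,p,\delta_2,\Delta,\tau$ \cite[Theorem 7.7.6]{Hor}. Up to a negligible error, the symbol is an inert function times $e(PS)$, where the critical value $S$ is smooth in all the parameters.

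Let $x(z,p)$ be the solution near $x_0$ of $\phi_y(x,y,p)=-\eta$. If $\Delta=0$, the critical point has $x_1=x_2=x(z,p+\delta)$ and $y_2=y$, with $y_1$ determined by $\phi_x(x_1,y_1,p)=\phi_x(x_1,y,p+\delta)$. Hence $S=0$. If $\delta=0$, the critical point is $y_1=y_2=y$, $x_1=x(z,p)$, $x_2=x(z,p+\Delta)$, and again $S=0$. Differentiating the critical value gives
\[
\frac{\partial S}{\partial\delta_2}\Big|_{\delta=0}=\Hc_\tau(z,p+\Delta)-\Hc_\tau(z,p),\qquad\Hc_\tau(z,p)=\phi_{p_2}(x(z,p),y,p)=\frac{x(z,p)^2-y^2}{p_1}.
\]
By Taylor's formula, $S=\delta_2(\Delta_1S_1+\Delta_2S_2)$, where $S_j$ is smooth and equals $\partial\Hc_\tau/\partial p_j$ at $\delta=\Delta=0$.

At $\tau=0$, the equation for $x=x(z,p)$ reads $p_1\eta-2p_2y=p_1^2/(x+y)^2$. That is,
\begin{equation}\label{eq:xplusy}
x+y=p_1/\sqrt s .
\end{equation}
Since $x^2-y^2=(x+y)^2-2y(x+y)$, we get $\Hc_0=\Hc$. The proposition follows because $|\delta|+|\Delta|+|\tau|\ll H^{-3}$.
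\end{proof}

\subsubsection*{Localization in phase space}
We have $P|\delta||\Delta|\ll P\varrho$. So the derivatives of order $j$ of $\sigma=\sum_\Delta c_\Delta\sigma_\Delta$ are $O((P\varrho)^j)$. For a square $\mathsf B$ of side $\varrho$, put $\norm\sigma_{\mathsf B}^2=\varrho^{-2}\int_{\mathsf B}|\sigma|^2$.

\begin{prop}\label{prop:box}
Up to a negligible error, $\norm{\Op(\sigma)}\lessapprox(P\varrho^2)^{1/2}\sup_{\mathsf B}\norm\sigma_{\mathsf B}$.
\end{prop}

\begin{proof}
Write $\sigma=\sum\sigma_{I,J}$ by a smooth partition of unity. Here $\sigma_{I,J}$ is supported in $I\times J$, and $I,J$ run over intervals of length $\varrho$ with bounded overlap. As $\varrho^{-1}\ll P\varrho$, the pieces satisfy the same derivative bounds as $\sigma$. Let $I^*,J^*$ be the $K^\epsilon\varrho$-neighborhoods of $I,J$, and put $\Pi_J=\mathcal F^{-1}1_J\mathcal F$.

The kernel of $\Op(\sigma_{I,J})$ is $P\int\sigma_{I,J}(y,\eta)e(P(y-y')\eta)\,d\eta$. By integration by parts, it decays rapidly in $|y-y'|/\varrho$. In the same way, the kernel of $\mathcal F\Op(\sigma_{I,J})\mathcal F^{-1}$ decays rapidly in $|\eta-\eta'|/\varrho$. Thus $\Op(\sigma_{I,J})$ differs negligibly from $\Pi_{J^*}1_I\Op(\sigma_{I,J})\Pi_J1_{I^*}$. Bounding the middle factor by its Hilbert--Schmidt norm, we obtain for unit vectors $F_1,F_2$, up to a negligible error,
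\[
|\langle\Op(\sigma)F_1,F_2\rangle|\le(P\varrho^2)^{1/2}\sup_{\mathsf B}\norm\sigma_{\mathsf B}\sum_{I,J}\norm{\Pi_J1_{I^*}F_1}_2\norm{1_I\Pi_{J^*}F_2}_2 .
\]
By Cauchy--Schwarz and Plancherel's theorem, the last sum is $O(K^\epsilon)$.
\end{proof}

By \eqref{eq:parameters}, the bound \eqref{eq:Xgoal} will follow if every square $\mathsf B$ satisfies
\begin{equation}\label{eq:Bgoal}
\sum_\Delta c_\Delta\norm{\sigma_\Delta}_{\mathsf B}\lessapprox\frac1Q\cdot\frac{LH}{Q|\delta|}.
\end{equation}

\subsubsection*{The exponential sum}
We need two facts about $\Hc$, which are proved in Section \ref{sec:derivatives}. For $\ee=(e_1,e_2)$, write $t_\ee(z)=\partial_\ee s=e_1\eta-2e_2y$.

\begin{prop}\label{prop:derivatives}
The following hold for $(z,p)$ near $(z_0,p_0)$, uniformly in the unit vector $\ee$.
\begin{enumerate}
\item[(i)] The determinant of the $2\times2$ matrix $\nabla_z\nabla_p\,\partial_\ee\Hc$ has modulus $\gg1$.
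\item[(ii)] There are smooth functions $\mathsf M_1(z,p)$ and $\mathsf M_2(z,p)$, whose values are linearly independent symmetric matrices, such that for every vector $\ee'$,
\[
\nabla_p^2\,\partial_{\ee'}\partial_\ee\Hc=\nu_1\mathsf M_1+\nu_2\mathsf M_2 .
\]
The scalars $\nu_1,\nu_2$ do not depend on $p$, and $t_\ee(z)^2|\ee'|\ll|\nu_1|+|\nu_2|\ll|\ee'|$.
\end{enumerate}
\end{prop}

Fix $\mathsf B$ and $\Delta$. Put $\mu=|\delta||\Delta|/\varrho\ll1$ and $E=P|\delta||\Delta|=\mu P\varrho$. Let $\chi_{\mathsf B}$ be a smooth majorant of $\mathsf B$ at scale $\varrho$. Then
\begin{equation}\label{eq:meansquare}
\norm{\sigma_\Delta}_{\mathsf B}^2\le\frac1{Q^4\varrho^2}\sum_{\Delta'\in\Lc}\int\chi_{\mathsf B}(z)\sum_pa_\Delta(z,p+\Delta')\overline{a_\Delta(z,p)}\,e\big(E(F_\Delta(z,p+\Delta')-F_\Delta(z,p))\big)\,dz .
\end{equation}
By part (i) and the smallness of the supports, the gradient of the phase in $z$ has size $E|\Delta'|$. Its higher derivatives are $O(E|\Delta'|)$. Integration by parts in $z$ therefore restricts us to
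\[
|\Delta'|\le r_0:=\frac{K^\epsilon}{E\varrho},\qquad\text{where}\qquad Qr_0\ll\frac{K^\epsilon L^8}{\mu Q}\le\frac{K^\epsilon L}\mu .
\]
There are $\lessapprox(L/\mu)^2$ such $\Delta'$. Estimating the sum over $p$ trivially gives
\begin{equation}\label{eq:bad}
\norm{\sigma_\Delta}_{\mathsf B}\lessapprox\frac L{\mu Q}.
\end{equation}

Call $\Delta$ \emph{good} if $|t_\ee(z)|\ge1/H$ on the support of $\chi_{\mathsf B}$, where $\ee=\pm\Delta/|\Delta|$. For good $\Delta$ we remove the factor $L$ from \eqref{eq:bad}. Fix $z$ and $\Delta'\neq0$, and apply part (ii) with $\ee'=\Delta'$. Put $\Theta=E(|\nu_1|+|\nu_2|)$, so that
\[
H^{-2}E|\Delta'|\ll\Theta\ll E|\Delta'|\le K^\epsilon/\varrho .
\]
The Hessian in $p$ of the phase in \eqref{eq:meansquare} is
\[
E\int_0^1(\nu_1\mathsf M_1+\nu_2\mathsf M_2)(z,p+\xi\Delta')\,d\xi+O(H^{-3}E|\Delta'|).
\]
The error is $O(\Theta/H)$. The main term differs from the constant matrix $E(\nu_1\mathsf M_1+\nu_2\mathsf M_2)(z_0,p_0)$, whose norm is $\asymp\Theta$, by a small multiple of $\Theta$.

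A binary quadratic form is determined by its values at two basis vectors and their sum. So along one of these three vectors of $\Lc$, the second derivative of the phase has size $\Theta/Q^2$ throughout. We apply the second derivative test and partial summation on each of the $O(Q)$ lattice lines in this direction. The sum over $p$ is then $O(Q\Theta^{1/2}+Q^2\Theta^{-1/2})$. Also
\[
\sum_{0<|\Delta'|\le r_0}(E|\Delta'|)^{-1/2}\ll(Qr_0)^2(Er_0)^{-1/2}\le(Qr_0)^2\varrho^{1/2}.
\]
Including the term $\Delta'=0$, we obtain
\[
\norm{\sigma_\Delta}_{\mathsf B}^2\lessapprox\frac1{Q^2}\Big(1+\frac{L^2}{\mu^2}\Big(\frac1{Q\varrho^{1/2}}+H\varrho^{1/2}\Big)\Big).
\]
By \eqref{eq:parameters}, the two inner terms are $L^{-1/2}H^{-3/2}$ and $L^{-3/2}H^{-5/2}$. Both are at most $L^{-2}$. Hence
\begin{equation}\label{eq:good}
\norm{\sigma_\Delta}_{\mathsf B}\lessapprox\frac1{\mu Q}\qquad\text{for good }\Delta .
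\end{equation}

It remains to sum over $\Delta$. If $\Delta$ is not good, it lies within an angle $O(1/H)$ of a line that depends only on $\mathsf B$. The number of such $\Delta$ with $Q|\Delta|\asymp n$ is $O(n+n^2/H)$. Since $Q|\Delta|\ll H^2$, we have
\[
\sum_\Delta\frac1{Q|\Delta|}\ll H^2,\qquad\sum_{\Delta\text{ not good}}\frac1{Q|\Delta|}\ll H .
\]
Finally, $\mu^{-1}=\frac{LH}{Q|\delta|}\cdot\frac{H^2}{Q|\Delta|}$. So \eqref{eq:bad} and \eqref{eq:good} give
\[
\sum_\Delta c_\Delta\norm{\sigma_\Delta}_{\mathsf B}\lessapprox\frac1Q\cdot\frac{LH}{Q|\delta|}\cdot\frac{H^2+LH}{H^2}.
\]
As $L\le H$, this is \eqref{eq:Bgoal}. Proposition \ref{prop:operators} follows.

\subsection{Bounds on Derivatives}\label{sec:derivatives}

\begin{proof}[Proof of Proposition \ref{prop:derivatives}]
Put $\zeta=-2y\neq0$. Then $s=p_1\eta+p_2\zeta$ and $\Hc=p_1s^{-1}+\zeta s^{-1/2}$. Write $\alpha=e_1$ and $t=t_\ee=e_1\eta+e_2\zeta$. The pair $(\alpha,t)$ determines $\ee$, and
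\[
F:=\partial_\ee\Hc=\alpha s^{-1}-t\big(p_1s^{-2}+\tfrac12\zeta s^{-3/2}\big).
\]

(i) By continuity and compactness, it suffices to show that the determinant is nonzero at $(z_0,p_0)$ for each $\ee\neq0$. For $c\in\rr$ and $c_1,c_2>0$, consider the substitutions
\[
(p_2,\eta)\mapsto(p_2-cp_1,\ \eta+c\zeta),\qquad(p_1,p_2,\eta,\zeta)\mapsto(c_1^2p_1,\ c_1c_2^3p_2,\ c_2^2\eta,\ c_1c_2^{-1}\zeta).
\]
They act linearly on $p$ and on $z$ separately, multiply $\Hc$ by a constant, and preserve $\zeta\sqrt s/p_1$. We may therefore assume that $p=(1,0)$ and $\eta=1$. By \eqref{eq:xplusy}, the new value of $\zeta$ is $-2y_0/(x_0+y_0)$. Hence $w:=3\zeta/4$ lies in $(-3/2,0)$. Differentiating $F$ at this point gives
\begin{align*}
F_{p_1\eta}&=(2+w)\alpha-(2+\tfrac32w)t,&\zeta F_{p_1\zeta}&=(1+2w)t-(1+w)\alpha,\\
\zeta^{-1}F_{p_2\eta}&=(4+w)\alpha-(6+\tfrac52w)t,&F_{p_2\zeta}&=(4+3w)t-(3+w)\alpha .
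\end{align*}
Therefore
\begin{align*}
F_{p_1\eta}F_{p_2\zeta}-F_{p_1\zeta}F_{p_2\eta}&=-2\alpha^2+(4-w)\alpha t+\big(\tfrac12w^2+\tfrac52w-2\big)t^2\\
&=-2\big(\alpha-(1-\tfrac14w)t\big)^2+\tfrac18w(12+5w)t^2 .
\end{align*}
For $-3/2<w<0$ this form is negative definite in $(\alpha,t)$.

(ii) Define $\alpha',t'$ from $\ee'$ in the same way, and put $\nu_1=tt'$ and $\nu_2=\alpha t'+\alpha't$. Then
\[
\partial_{\ee'}\partial_\ee\Hc=\nu_1\big(2p_1s^{-3}+\tfrac34\zeta s^{-5/2}\big)+\nu_2\big(-s^{-2}\big).
\]
Let $\mathsf M_1,\mathsf M_2$ be the Hessians in $p$ of the two functions in parentheses. For fixed $z$, use $(p_1,s)$ as linear coordinates. The first function has mixed derivative $-6s^{-4}\ne0$. The second has zero mixed derivative and nonzero second derivative in $s$. So $\mathsf M_1$ and $\mathsf M_2$ are independent. Finally, the linear map $(t',\alpha')\mapsto(\nu_1,\nu_2)$ has determinant $t^2$ and norm $O(1)$, which gives the stated bounds.
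\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{remark}
For a general interval length $M$, the critical range in Section \ref{sec:offdiag} involves about $Q^2$ operators, with $Q=K^{1/2}M^{-3/2}$. One must save a factor $Q/M$ over the triangle inequality. A saving of $Q^\gamma$ thus corresponds to $\theta=(1-\gamma)/(5-3\gamma)$. The value $\gamma=0$ gives $1/5$, and Proposition \ref{prop:operators} with $L=H$ is the case $\gamma=1/7$. To reach Conjecture \ref{conj:single} along these lines, one would need full square-root cancellation, $\gamma=1$.
\end{remark}

\section{Quantum Variance and Symmetric Square \texorpdfstring{$L$}{L}-Functions}\label{sec:applications}

Let $\Gamma$ be cocompact, and let $N$ be the discriminant of the quaternion algebra. The Jacquet--Langlands correspondence sends the forms in $H_k(\Gamma)$ to distinct newforms of weight $k$ and level $N$. We write $\lambda_f$ for the Hecke eigenvalues of the lift of $f$. We use Nelson's reduction in the following form. It combines his period formulas with \cite[(8.1)]{Nelson}; see also \cite[Section 3]{Creech}.

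\begin{lemma}[\cite{Nelson}]\label{lem:nelson}
Let $\Psi$ be a nonconstant Hecke--Maass form on $\Gamma\backslash\hh$. There are a nonsquare integer $D_0>0$ and smooth functions $\psi_\ell$ on $(0,\infty)$, for $\ell\ne0$, satisfying
\[
(y\partial_y)^i\psi_\ell(y)\ll_{i,j}|\ell|^{-j}(y+1/y)^{-j}\qquad(i,j\ge0),
\]
such that for all $f\in H_k(\Gamma)$,
\[
\mu_f(\Psi)\ll_{\Psi,\epsilon}k^{-1+\epsilon}+\frac1{kL(1,\sym^2f)}\sum_{0<|\ell|<k^\epsilon}|\ell|^{10}\sum_{a}\Big|\sum_{\substack{n\ge1\\ n\equiv a\ (\mathrm{mod}\ 2\ell)}}\lambda_f\Big(\frac{|n^2-D_0\ell^2|}{4d_{\ell,a}}\Big)\psi_\ell\Big(\frac nk\Big)\Big| .
\]
Here $a$ runs over a set of classes modulo $2\ell$, and the $d_{\ell,a}$ are positive integers for which the argument of $\lambda_f$ is an integer throughout the class. These data do not depend on $f$ or $k$.
\end{lemma}

\begin{proof}[Proof of Corollary \ref{cor:variance}]
We may assume that $\Psi$ is nonconstant, so that $\tilde\nu(\Psi)=0$. In Lemma \ref{lem:nelson}, the terms with $n\notin[K^{1-\epsilon},K^{1+\epsilon}]$ are negligible. Apply a smooth dyadic partition to the others, and separate $n$ from $k$ by Mellin inversion of $\psi_\ell$ on the imaginary axis. The Mellin transform decays faster than any power, which absorbs the Sobolev norms of the resulting test functions.

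Write $n=2|\ell|r+a$ with $0\le a<2|\ell|$. We obtain sums as in Theorem \ref{thm:main}, with $X=K^{1+O(\epsilon)}$ and
\[
q(r)=\frac{(2|\ell|r+a)^2-D_0\ell^2}{4d_{\ell,a}},\qquad A\le\ell^2,\qquad|B|\le2A,\qquad D\le D_0\ell^4 .
\]
Their number is $K^{O(\epsilon)}$. Choose $\Bc_k(N)$ to contain the normalized newforms. By Cauchy--Schwarz, \eqref{eq:newform} and Theorem \ref{thm:main},
\[
\sum_{|k-K|\le K^\theta}\ \sum_{f\in H_k(\Gamma)}|\mu_f(\Psi)|^2\ll K^{\theta-1+2\epsilon}+K^{-1+O(\epsilon)}\cdot K^{1+\theta}\ll K^{\theta+O(\epsilon)}.\qedhere
\]
\end{proof}

We have not tracked the dependence on $\Psi$, which is needed in order to treat an arbitrary smooth test function. It is discussed in \cite[Section 3 and Appendix A]{Creech}.

\begin{proof}[Proof of Corollary \ref{cor:single}]
Take $K=k$ and $\theta=3/16$ in Corollary \ref{cor:variance}. Discard the other weights and apply Chebyshev's inequality. The last statement follows because $|H_k(\Gamma)|\asymp k$.
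\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
We have $L(s,\sym^2f)=\zeta(2s)\sum_n\lambda_f(n^2)n^{-s}$. Let $L_\infty$ be its gamma factor. The approximate functional equation \cite[Theorem 5.3]{IK} gives
\[
L(1/2,\sym^2f)=2\sum_{n\ge1}\frac{\lambda_f(n^2)}{\sqrt n}\cdot\frac1{2\pi i}\int_{(\epsilon)}\frac{L_\infty(1/2+s)}{L_\infty(1/2)}\zeta(1+2s)n^{-s}e^{s^2}\frac{ds}s .
\]
On a line $\Re s=c>0$, the quotient of gamma factors is $O_c(k^c)$. So the terms with $n>K^{1+\epsilon}$ are negligible. Divide the others smoothly into dyadic ranges $n\asymp X$. For each $s$ and $X$, apply Theorem \ref{thm:main} with $N=1$, $q(x)=x^2$ and $\theta=3/16$. Minkowski's inequality then gives
\[
\sum_{|k-K|\le K^{3/16}}\ \sum_{f}|\rho_f(1)|^2\,|L(1/2,\sym^2f)|^2\ll K^{3/16+O(\epsilon)}.
\]
By \eqref{eq:newform} we have $|\rho_f(1)|^2\gg K^{-1-\epsilon}$, and the corollary follows.
\end{proof}

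\begin{thebibliography}{WWZ26}

\bibitem[Blo08]{Blomer} V. Blomer, \emph{Sums of Hecke eigenvalues over values of quadratic polynomials}, Int. Math. Res. Not. IMRN (2008); arXiv:0803.4301.

\bibitem[Cre25]{Creech} S. Creech, \emph{Cancellation in sums of Hecke eigenvalues over quadratic polynomials and mass equidistribution}, arXiv:2508.18666.

\bibitem[HL94]{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. (2) \textbf{140} (1994).

\bibitem[HS10]{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. (2) \textbf{172} (2010).

\bibitem[H\"or73]{Hor73} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973).

\bibitem[H\"or83]{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

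\bibitem[HSZ23]{HSZ} B. Huang, Q. Sun and H. Zhang, \emph{Analytic twists of $\mathrm{GL}_2\times\mathrm{GL}_2$ automorphic forms}, Math. Nachr. \textbf{296} (2023).

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[Jun16]{Jung} J. Jung, \emph{Quantitative quantum ergodicity and the nodal domains of Hecke--Maass cusp forms}, Comm. Math. Phys. \textbf{348} (2016).

\bibitem[Jut92]{Jutila} M. Jutila, \emph{Transformations of exponential sums}, Proceedings of the Amalfi Conference on Analytic Number Theory, Univ. Salerno, 1992.

\bibitem[KY23]{KY} R. Khan and M. P. Young, \emph{Moments and hybrid subconvexity for symmetric-square $L$-functions}, J. Inst. Math. Jussieu \textbf{22} (2023); arXiv:2009.08419.

\bibitem[KMV02]{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. \textbf{114} (2002).

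\bibitem[Lam14]{Lam1} J. W. C. Lam, \emph{A local large sieve inequality for cusp forms}, J. Th\'eor. Nombres Bordeaux \textbf{26} (2014), 757--787.

\bibitem[Lam15]{Lam2} J. W. C. Lam, \emph{The second moment of the central values of the symmetric square $L$-functions}, Ramanujan J. \textbf{38} (2015).

\bibitem[LS03]{LS} W. Luo and P. Sarnak, \emph{Mass equidistribution for Hecke eigenforms}, Comm. Pure Appl. Math. \textbf{56} (2003).

\bibitem[Nel22]{Nelson} P. D. Nelson, \emph{Quadratic Hecke sums and mass equidistribution}, Int. Math. Res. Not. IMRN (2022); arXiv:2001.08704.

\bibitem[RS94]{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).

\bibitem[TT13]{TT} N. Templier and J. Tsimerman, \emph{Non-split sums of coefficients of $\mathrm{GL}(2)$-automorphic forms}, Israel J. Math. \textbf{195} (2013).

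\bibitem[WWZ26]{WWZ} H. Wang, X. Wang and T. Zhu, \emph{Shifted convolution sums and quantitative quantum ergodicity in short spectral intervals}, arXiv:2612.42146.

\end{thebibliography}

\end{document}
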